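# Λ-schemes of finite type come from tori and complex multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the geometry of schemes of finite type over a number ring that carry commuting Frobenius lifts at almost all primes. Each normalized geometric component is a finite quotient of a toric partial compactification of a torus torsor over a CM abelian variety. No properness, smoothness or polarization is assumed. Over $\mathbf Z$ this gives the toric uniformization theorem proposed by Borger. It also answers the Λ-geometric form of Hilbert's twelfth problem posed by Borger and de Smit: the ray class fields of $K$ are generated by the periodic points of one Λ-scheme of finite type only when $K$ is $\mathbf Q$ or imaginary quadratic.

## 1. Introduction

Let $K$ be a number field. A **Λ-variety** over $K$ is a reduced $K$-scheme $X$ together with the following data:

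- a flat separated model $\mathcal X$ of finite type over some $\mathcal O_K[1/n]$;
- commuting endomorphisms $\psi_\mathfrak p$ of this model, for $\mathfrak p\nmid n$, such that $\psi_\mathfrak p$ is the $N\mathfrak p$-power Frobenius on the fibre $\mathcal X_\mathfrak p$.

We may always enlarge $n$. We define $\psi_\mathfrak a$ multiplicatively. A **Λ-map** is a morphism or rational map commuting with almost all (that is, all but finitely many) $\psi_\mathfrak p$. For a finite extension $L/K$, the scheme $X_L$ is a Λ-variety with $\psi_\mathfrak P=\psi_\mathfrak p^{f(\mathfrak P/\mathfrak p)}$.

A Λ-variety $Z$ is **standard** if it is a torsor under a split torus $T$ over an abelian variety $A$, and has a rational point fixed by almost all $\psi_\mathfrak p$. Examples, over a large enough field, are split tori, CM abelian varieties, and the $\mathbf G_m$-torsors of symmetric line bundles on them.

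### Previous work

Gurney [Gu] showed that CM elliptic curves and their moduli carry canonical Λ-structures. He constructed a Λ-structure on a projective line which generates the ray class fields of an imaginary quadratic field. Borger and de Smit [BdS] showed that the periodic loci of any Λ-scheme of finite type generate abelian extensions. Their question (Q1) asks whether one such scheme can generate all ray class fields of $K$. They proved this for $\mathbf Q$ and for imaginary quadratic fields, and left other fields open.

Over $\mathbf Z$, Borger [Bo] proved that the cohomology of a Λ-scheme of finite type is of Artin–Tate type. He proposed a "toric uniformization theorem", saying that all such schemes come from toric varieties. Clauwens [Cl] had treated the affine line.

The closest structure theorems come from dynamics. Extending Dinh–Sibony [DS], Ji, Song and Xie [JSX] proved that commuting *polarized* endomorphisms of a normal *projective* variety, of multiplicatively independent degrees, are uniformized by torus torsors over abelian varieties. They also relate complex multiplication to abelian backward orbits. Ji, Xie and Zhang [JXZ] uniformize affine systems having a dense, almost invariant set of cyclotomic integral points of bounded house.

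The definition of a Λ-variety supplies neither a polarization nor archimedean bounds. The maps $\psi_\mathfrak p$ are not even assumed to be finite, or to have the degree of Frobenius.

### Results

**Theorem A (uniformization).** *Let $X$ be a normal, geometrically integral Λ-variety. After a finite extension of $K$, we have $X=X'/\Gamma$, where $X'$ is a normal Λ-variety, $\Gamma$ is a finite group of Λ-automorphisms, and:*

1. *$X'$ contains a dense, open, $\Gamma$-stable standard Λ-variety $Z$. It is a $T$-torsor over an abelian variety $A$ with complex multiplication, and its complement is stable under almost all $\psi_\mathfrak p$.*
2. *The action of $T$ extends to $X'$, and $\psi_\mathfrak p(tx)=t^{N\mathfrak p}\psi_\mathfrak p(x)$ for almost all $\mathfrak p$.*

*Moreover, after a finite extension, every Λ-variety is covered by the images of finitely many quasi-finite Λ-morphisms from standard Λ-varieties.*

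**Theorem B (toric uniformization).** *Suppose that $K$ has no CM subfield, for example $K=\mathbf Q$. Then $A=0$ for each normalized geometric component of a Λ-variety over $K$. That component is therefore a finite quotient of a toric variety with its power maps.*

In particular, if $B$ is a λ-ring that is finitely generated as a ring, the normalization of $(B\otimes\overline{\mathbf Q})_{\rm red}$ is a finite product of invariant rings $\overline{\mathbf Q}[M]^\Gamma$, with $M$ a normal affine monoid and $\Gamma$ finite.

Call $x\in X(\overline K)$ **special** if $\{\psi_\mathfrak a(x):\mathfrak a\text{ prime to }S\}$ is finite for some finite set of primes $S$. All points of the periodic loci of [BdS] are special. Let $K_X$ be the field generated by the special points.

View the infinity types of the algebraic Hecke characters of $K$ as characters of $\mathrm{Res}_{K/\mathbf Q}\mathbf G_m$. Let $R$ be the identity component of their common kernel. Let $K^{\rm cm}\subset K^{\rm ab}$ be the fixed field of $R(\widehat{\mathbf Z}):=R(\mathbf A_f)\cap\widehat{\mathcal O}_K^\times$ under the Artin map.

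**Theorem C (Hilbert's twelfth problem for Λ-schemes).**

1. *For every Λ-variety $X$, the field $K_X$ lies in a finite extension of $K^{\rm cm}$. If $K$ has no CM subfield, it lies in a finite extension of $K\mathbf Q^{\rm ab}$.*
2. *Suppose that $K$ is neither $\mathbf Q$ nor imaginary quadratic, and let $P$ be any cofinite set of primes. Then no $K_X$ contains all ray class fields with conductor supported on $P$. Thus (Q1) has a negative answer for $K$ and $P$.*

These theorems concern generic fibres and almost all primes. We do not classify integral models at the remaining primes.

The proof has three main steps. First, the multipliers of the $\psi_\mathfrak a$ at a suitable special point are Hecke characters (§§3–4). Next, Chebotarev's theorem in characteristic $p$ turns this into the existence of nonzero cohomology classes on a finite cover (§§4–5). Finally, these classes build the torus torsor one dimension at a time (§§6–7).

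## 2. Preliminaries

Fix $\overline K\subset\mathbf C$, and write $\sigma_\mathfrak a$ for the Artin symbol.

Products of Λ-varieties are Λ-varieties, and so are closed subsets stable under almost all $\psi_\mathfrak p$. If $\psi_\mathfrak p$ maps an irreducible component $X_i$ into $X_j$, then $\mathcal X_{i,\mathfrak p}\subset\mathcal X_{j,\mathfrak p}$. For almost all $\mathfrak p$ this forces $i=j$, and $\psi_\mathfrak p$ is dominant on $X_i$ because it is surjective on the fibre. Dominant maps lift to the normalization. The normalization is again a Λ-variety, since the Frobenius condition on a reduced fibre can be checked at its generic points.

For normal integral $X$ we take $\mathcal X$ normal, with nonempty geometrically normal fibres. We take these fibres geometrically integral if $X$ is. A **cover** is a finite surjective Λ-morphism of normal, geometrically integral Λ-varieties, defined over a finite extension of $K$. The Galois closure of a cover is a cover, being a normalized component of a fibre power.

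**Lemma 2.1.** *Let $\psi$ be a Frobenius lift on a flat scheme of finite type over $\mathcal O_{K_\mathfrak p}$.*

1. *Two periodic integral points with the same reduction are equal. Every periodic integral point is unramified, and Frobenius acts on it as $\psi$.*
2. *Every smooth point of the special fibre has a periodic lift, its Teichmüller lift. This lift is an isolated fixed point of an iterate of $\psi$.*

*Proof.* On a formal affine neighbourhood, $\psi^*b=b^q+\varpi b'$, where $q=N\mathfrak p$ and $\varpi$ is a uniformizer. So $\psi$ takes points at distance $\delta<1$ to points at distance at most $\max(\delta^q,|\varpi|\delta)$. This gives uniqueness. Apply uniqueness to $\psi(y)$ and $\sigma(y)$, for any Frobenius element $\sigma$, to finish (1).

For (2), apply the contraction principle to the residue disc over an unramified extension. The fixed point is isolated because $d\psi\equiv0 \pmod \varpi$. ∎

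On a Λ-variety, Teichmüller lifts are therefore algebraic and Zariski dense. They are special, because every $\psi_\mathfrak a$ preserves the finite set of $\mathfrak p$-integral fixed points of $\psi_\mathfrak p^m$.

If $x$ is special, the Galois conjugates of its finite orbit form a finite set. This set injects under reduction at almost all places. Hence
$$\psi_\mathfrak l=\sigma_\mathfrak l\ \text{ on the Galois orbit of }x,\quad\text{for almost all }\mathfrak l. \tag{2.1}$$
Here $K(x)/K$ is abelian by Chebotarev's theorem, since the $\psi_\mathfrak l$ commute (compare [BdS]). In particular, a rational special point is fixed by almost all $\psi_\mathfrak l$.

**Lemma 2.2.** *Let $\pi:\mathcal Y\to\mathcal X$ be a finite dominant map of normal integral models, commuting with Frobenius lifts $\psi$ at $\mathfrak l$. Suppose $\pi$ is étale over the generic points of $\mathcal X_\mathfrak l$. Then*
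$$K(X)\otimes_{\psi^*,K(X)}K(Y)\xrightarrow{\ \sim\ }K(Y).$$
*Consequently the branch locus $B\subset X$ satisfies:*

1. *$\psi(B)\subset B$;*
2. *if $\psi$ is étale at $x$ and $\psi(x)\in B$, then $x\in B$;*
3. *if $\psi(x)\notin B$, then $\psi$ maps the geometric fibre $\pi^{-1}(x)$ bijectively to $\pi^{-1}(\psi x)$.*

*Proof.* Over the local ring at a generic point of $\mathcal X_\mathfrak l$, the map $\mathcal Y\to\psi^*\mathcal Y$ is a map of finite étale schemes. Its reduction is the relative Frobenius, so it is an isomorphism. Thus $Y$ is the normalization of $X$ in the generic fibre of $\psi^*Y$, and (1)–(3) follow. ∎

## 3. Towers of preimages

Let $X$ be a normal integral Λ-variety and $\varphi$ a dominant Λ-endomorphism. Let $\pi_n:Y_n\to X$ be the normalization of $X$ in the field extension given by $\varphi^n$. Then $\varphi^n=\pi_nj_n$, with $j_n:X\to Y_n$ a birational morphism. Define $\mathcal Y_n\to\mathcal X$ in the same way.

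**Proposition 3.1.**

1. *There is a finite set $S$, independent of $n$, such that for $\mathfrak l\notin S$ the map $\psi_\mathfrak l$ induces a Frobenius lift on $\mathcal Y_n$ to which Lemma 2.2 applies.*
2. *There is a dense smooth open subset $U=U(\varphi)$ of $X$ over which every $\pi_n$ is étale.*

*Proof.* Choose $S$ such that, away from $S$:

- $\varphi$ extends to $\mathcal X$ and commutes with the $\psi_\mathfrak l$;
- $\varphi$ is finite étale over a fibrewise dense open subset $\mathcal V$, with generic fibre $V$;
- the closure of each component of $X\setminus V$ meets every fibre.

Let $\mathfrak l\notin S$. Preimages under $\varphi$ of generic points of $\mathcal X_\mathfrak l$ are again such points. So $\varphi^n$ is finite étale over each of them, and $j_n$ is an isomorphism there. The fibre $\mathcal Y_{n,\mathfrak l}$ is thus generically reduced, and hence reduced because $\mathcal Y_n$ is normal. The map $\psi_\mathfrak l$ extends to $\mathcal Y_n$ by normality. It is Frobenius generically on this fibre, so it is Frobenius everywhere on it. This proves (1).

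For (2), fix one $\mathfrak l\notin S$, and put $\psi=\psi_\mathfrak l$ and $q=N\mathfrak l$. Let $\mathcal B_n$ be the finite set of prime divisors in the branch locus of $\pi_n$, and let $E\in\mathcal B_n$.

The branch locus lies in $\bigcup_{i<n}\overline{\varphi^i(X\setminus V)}$. So $E$ is the closure of the image of a component of $X\setminus V$, and its closure in $\mathcal X$ meets $\mathcal X_\mathfrak l$. Let $\zeta$ be a generic point of the intersection. The ring $\mathcal O_{\mathcal X,\zeta}$ is regular of dimension two. The map $\psi^*$ is a local endomorphism of it with zero-dimensional closed fibre, hence flat. So $\psi$ takes horizontal prime divisors through $\zeta$ to such divisors. By Lemma 2.2(1), the forward orbit of $E$ stays in $\mathcal B_n$ and is finite.

Let $g$ be a local equation of $E$ at $\zeta$. Suppose that for every $k$, the map $\psi^k$ is generically étale along every component of $\operatorname{div}(\psi^{k*}g)$ through $\zeta$. By Lemma 2.2(2), this divisor is then a sum of distinct members of $\mathcal B_n$. That is impossible for large $k$, since $\psi^{k*}g\equiv g^{q^k}\pmod{\mathfrak l}$.

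Hence $E$ lies in the forward orbit of a ramification divisor of $\psi$, and that orbit is finite. As $\psi$ has finitely many ramification divisors, $\bigcup_n\mathcal B_n$ is finite. Remove these divisors and the singular locus, and apply purity of the branch locus. ∎

If $X$ is geometrically integral, put $F=\overline K(X)$. Let $F_\infty\subset\overline F$ be the compositum of the Galois closures of the $\overline K(Y_n)$, and put
$$G(\varphi)=\mathrm{Gal}(F_\infty/F).$$
By Lemma 2.2, for $\mathfrak l\notin S$, every extension of $\psi_\mathfrak l^*$ to $\overline F$ maps $F_\infty$ into itself.

## 4. Multipliers are Hecke characters

### 4.1. Canonical coordinates

We recall the theory of ordinary Frobenius lifts [Mo, Ch. III §1]. Let $X$ be normal and integral of dimension $d$. Suppose $K_\mathfrak p=\mathbf Q_p$, and fix an embedding $\overline K\subset\overline{\mathbf Q}_p$ inducing $\mathfrak p$. Put $k=\overline{\mathbf F}_p$, $W=W(k)$ and $\psi=\psi_\mathfrak p$.

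On the $p$-adic completion of the smooth locus, $\xi=p^{-1}\psi^*$ acts semilinearly on $\Omega^1$. The form $\xi(dt)$ is $t^{p-1}dt$ plus an exact form. So for local coordinates $t_i$, the Cartier operator sends $\bigwedge_i\xi(dt_i)$ modulo $p$ to $\bigwedge_i dt_i$. The linearization of $\xi$ is therefore invertible on a dense open subset $O\subset\mathcal X_\mathfrak p$, the **ordinary locus**.

By [Ka, Prop. 4.1.1], the solutions of $\xi\eta=\eta$ modulo powers of $p$ form an étale $\mathbf Z_p$-local system $\mathcal E$ of rank $d$ on $O$, with $\mathcal E\otimes\mathcal O=\Omega^1$. These forms are closed, because $\psi^*$ is divisible by $p^2$ on 2-forms. An endomorphism $g$ of $\mathcal X$ commuting with $\psi$ induces a map $g^{-1}\mathcal E\to\mathcal E$ over $O\cap g^{-1}O$.

Let $x$ be the Teichmüller lift of $\bar x\in O(k)$. We call $x$ an **ordinary point at $\mathfrak p$**. For $\eta\in\mathcal E_{\bar x}$, put $u_\eta=\exp\int_x\eta$. Extending $\psi$ semilinearly over $W$, we have $\psi^*u_\eta=u_\eta^p$.

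The series $u_\eta$ is integral, by Dwork's argument. Its terms of degree at most one are integral. If its terms of degree less than $j\ge 2$ are integral, then its term $v$ of degree $j$ satisfies $pv-p^jL(v)\equiv0\pmod p$, where $L$ is an integral semilinear operator. So $v$ is integral.

The $u_\eta$ identify the formal neighbourhood of $\bar x$ over $W$ with the formal torus whose character group is $\mathcal E_{\bar x}$. Three consequences follow.

- **(O1)** If $g$ commutes with $\psi$ and fixes $x$, then $g^*u_\eta=u_{g^*\eta}$. So $g$ is an endomorphism of the formal torus. It is determined by $dg_x$, and its action on the Tate module becomes isomorphic to $dg_x$ over $W$.
- **(O2)** If $\psi^m(x)=x$, then $\psi^m$ acts on the formal torus as $p^m$ times an automorphism. So each torsion point is a preimage of $x$ under an iterate of $\psi$ that is étale at that point. In particular, torsion points are algebraic.
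- **(O3)** The Tate module is $\mathrm{Hom}(\mathcal E_{\bar x},\mathbf Z_p(1))$ as a representation of $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p(x))$.

### 4.2. Hecke points

An algebraic Hecke character $\chi$ has a type $(n_\tau)$, indexed by the embeddings $\tau:K\to\overline K$. It satisfies $\chi((\alpha))=\prod_\tau\tau(\alpha)^{n_\tau}$ for $\alpha\equiv1$ modulo some modulus. Its $p$-adic avatar is the Galois character $\theta$ with $\theta(\sigma_\mathfrak a)=\chi(\mathfrak a)$. When $K_\mathfrak p=\mathbf Q_p$, the avatar is the $n_{\rm id}$-th power of the cyclotomic character on an open subgroup of inertia at $\mathfrak p$.

We use the following theorem of Serre, Waldschmidt and Henniart ([Se], [Wa], [He]; see [BH, §2.4]).

> A continuous character $\mathrm{Gal}(K^{\rm ab}/K)\to\overline{\mathbf Q}_p^\times$ whose values at almost all $\sigma_\mathfrak l$ lie in one number field is the avatar of an algebraic Hecke character.

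Call a smooth special point $x$ a **Hecke point** if there are algebraic Hecke characters $\chi_1,\dots,\chi_d$, each with $n_{\rm id}=1$, with the following property. The maps $(d\psi_\mathfrak a)_x$, for $\mathfrak a$ prime to some finite set and fixing $x$, are simultaneously triangularizable with diagonal entries $\chi_i(\mathfrak a)$. This property survives extension of $K$. It also passes to a Λ-subvariety that is smooth at $x$.

**Proposition 4.1.** *Every ordinary point $x$ at $\mathfrak p$ lying in $U(\psi_\mathfrak p)$ is a Hecke point. The torsion points of its formal torus give a representation*
$$\rho_x:\mathrm{Gal}(K^{\rm ab}/K(x))\to\mathrm{GL}_d(\mathbf Z_p),$$
*whose diagonal characters are the restrictions of the avatars of the $\chi_i$.*

*Proof.* Use the tower of $\varphi=\psi_\mathfrak p$. Let $\Sigma\subset U$ be the Galois orbit of $x$. Enlarge $S$ so that, outside $S$, the set $\Sigma$ is integral and satisfies (2.1).

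Let $\mathfrak l\notin S$. The points of $\pi_n^{-1}(\Sigma)$ are integral at $\mathfrak l$, because $\mathcal Y_n\to\mathcal X$ is finite. By Lemma 2.2(3), $\psi_\mathfrak l$ permutes them. By Lemma 2.1, they are unramified at $\mathfrak l$, and every Frobenius element at $\mathfrak l$ acts on them as $\psi_\mathfrak l$. Note that $S$ does not depend on $n$.

Let $y$ be a torsion point of the formal torus, with $\varphi^n(y)=x$. By (O2) and Zariski's main theorem, $j_n$ is an isomorphism over a neighbourhood of $j_n(y)$. Hence $y$ is defined over the maximal abelian extension unramified outside $S$, and $\psi_\mathfrak a(y)=\sigma_\mathfrak a(y)$ for all $\mathfrak a$ prime to $S$.

The symbols $\sigma_\mathfrak a$ fixing $x$ are dense in the stabilizer of $x$. By (O1), this stabilizer acts on the torsion points by group automorphisms. This defines $\rho_x$, and identifies $\rho_x(\sigma_\mathfrak a)$ with $(d\psi_\mathfrak a)_x$.

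These commuting matrices over $K(x)$ can be triangularized over one number field. Extend the diagonal characters from the open subgroup $\mathrm{Gal}(K^{\rm ab}/K(x))$ to $\mathrm{Gal}(K^{\rm ab}/K)$. Their Frobenius values still lie in one number field, so they are avatars of Hecke characters. By (O3), inertia at $\mathfrak p$ acts by the cyclotomic character. Thus $n_{\rm id}=1$. ∎

**Proposition 4.2.** *Suppose $X$ is geometrically integral. There is an integer $M\ge1$ such that $\gamma^M$ acts unipotently on $\mathcal E$ for every $\gamma\in\pi_1(O_k)$.*

*Proof.* We first show that only finitely many types occur at the Hecke points of $X$. Let $x,x'$ be two Hecke points, with types $(n_{i,\tau})$ and $(n'_{i,\tau})$. Choose a large prime $\ell$ split completely in $K$, and a valuation $w$ of $\overline K$ with $w(\ell)=1$. Let $\mathfrak l_\tau$ be the prime induced by $w\circ\tau$, and put $\mathfrak l=\mathfrak l_{\rm id}$. Then $w(\chi_i(\mathfrak l_\tau))=n_{i,\tau}$.

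Both points are integral at $w$, with smooth reduction. They are fixed by all $\psi_{\mathfrak l_\tau}^h$ for some $h\ge1$. The differentials of these maps are integral, so $n_{i,\tau}\ge0$. The eigenvalues of $\ell^{-h}d\psi_\mathfrak l^h$ are units, so both points are ordinary at $\mathfrak l$.

Now $g=\psi_{\mathfrak l_\tau}^h$ induces a map of rank one local systems $g^{-1}\det\mathcal E\to\det\mathcal E$. It is defined on a connected open subset of $\mathcal X_\mathfrak l$ containing both reductions, so its valuation is the same at both points. Thus $\sum_i n_{i,\tau}=\sum_i n'_{i,\tau}$. Together with nonnegativity, this proves the finiteness.

Return to $\mathfrak p$. Choose one $p$-adic avatar $\theta_j$ for each type that occurs. Choose a Frobenius element $s\in\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ acting trivially on $\mu_{p^\infty}$. Let $O^\circ\subset O$ be a dense open subset whose Teichmüller lifts lie in $U(\psi_\mathfrak p)$.

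Let $\bar x$ be a closed point of $O^\circ$ of degree $m$. By (O3), its Frobenius acts on $\mathcal E^\vee$ as $\rho_x(s^m)$. Hecke characters of the same type differ by a character of finite order. So each eigenvalue is $\theta_j(s)^m$ times a root of unity, for some $j$. These roots of unity have bounded degree over $\mathbf Q_p$, so one exponent $M$ kills all of them.

Let $\deg:\pi_1(O^\circ)\to\widehat{\mathbf Z}$ be the degree map. The identity
$$\prod_j\bigl(\gamma^M-\theta_j(s)^{M\deg\gamma}\bigr)^d=0\quad\text{on }\mathcal E^\vee$$
is a closed condition on $\gamma\in\pi_1(O^\circ)$. It holds for all Frobenius elements, hence for all $\gamma$ by Chebotarev's theorem. Take $\deg\gamma=0$, and note that $\pi_1(O^\circ_k)$ surjects onto $\pi_1(O_k)$. ∎

## 5. Abelian quotients of the tower

**Proposition 5.1.** *Let $X$ be a normal, geometrically integral Λ-variety of positive dimension, and let $x\in X(K)$ be a Hecke point. Let $\varphi$ be a Λ-endomorphism fixing $x$. Suppose that no eigenvalue of $d\varphi_x$ is zero or an algebraic unit. Then some open subgroup of $G(\varphi)$ surjects onto $\mathbf Z_r$, for some prime $r$.*

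*Proof.* **Reduction modulo $p$.** Choose a large prime $p$ split completely in $K$, and a prime $\mathfrak p\mid p$. As in the last proof, $x$ is ordinary at $\mathfrak p$. We may assume that:

- $\mathfrak p$ lies outside the set $S$ of Proposition 3.1, and $p>\deg\varphi$;
- the eigenvalues of $d\varphi_x$ are units at all places above $p$;
- $U(\varphi)$ has a normal crossings compactification with good reduction at $\mathfrak p$.

The finite levels of $G(\varphi)$ embed in iterated wreath products of the symmetric group on $\deg\varphi$ letters, so they have order prime to $p$. Specialization is an isomorphism on prime-to-$p$ fundamental groups [SGA1, XIII]. Hence $G(\varphi)$ is also the Galois group of the tower of $\varphi$ over $k(\mathcal X_\mathfrak p)$. We now work over $k$.

**A cover of the ordinary locus.** By Proposition 4.2, the algebraic monodromy group of $\mathcal E$ has unipotent identity component. So the elements of $\pi_1(O_k,\bar x)$ acting unipotently form an open normal subgroup. Let $O'\to O_k$ be the corresponding pointed cover, with function field $F'$. By Kolchin's theorem, $H^0(O',\mathcal E)\ne0$.

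Since $\varphi$ is étale at $\bar x$, we have $\varphi^{-1}\mathcal E\cong\mathcal E$ on a neighbourhood of $\bar x$. There, $O'$ is the pointed component of its own pullback under $\varphi$. So $\varphi$ lifts to a pointed rational self-map $\varphi'$ of $O'$, and
$$F'=k(\mathcal X_\mathfrak p)\cdot\varphi'^{\,n*}F'\quad\text{for all }n. \tag{5.1}$$
Let $\lambda$ be an eigenvalue of $\varphi'^*$ on $H^0(O',\mathcal E)\subset\mathcal E_{\bar x}$. It is an eigenvalue of $d\varphi_x$.

**From $\mathcal E$ to flat cohomology.** The Frobenius lift gives a natural map from forms on the formal lift of $O'$ to the de Rham–Witt forms $W\Omega^1_{O'}$. This map carries $\xi$ to the operator $\mathsf F$. For smooth varieties over $k$, the $\mathsf F$-fixed global sections of $W\Omega^1$ form the group $H^1_{\rm fl}(-,\mathbf Z_p(1))$ [Il, I.3.23 and I.5.7]. We obtain a map
$$H^0(O',\mathcal E)\longrightarrow H^1_{\rm fl}(O',\mathbf Z_p(1))$$
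compatible with $\varphi'$. It is injective, even after shrinking $O'$: the target is torsion-free, and a primitive section of $\mathcal E$ reduces to a nonzero 1-form.

Let $J$ be the Albanese variety of $F'$, that is, the universal abelian variety for rational maps. For each dense open $O''\subset O'$, the map $J^\vee(k)\to\mathrm{Pic}(O'')$ has finitely generated kernel and cokernel. This follows from the theory of the Picard variety and the Néron–Severi theorem on a normal projective model. The Kummer sequence therefore gives an exact sequence
$$0\to F'^\times\otimes\mathbf Q_p\to\varinjlim_{O''}H^1_{\rm fl}(O'',\mathbf Q_p(1))\to V_p(J^\vee(k))\to0.$$

Thus $\lambda$ is an eigenvalue on one of the outer terms. If it occurs on the left, it occurs on a finite-dimensional stable subspace of $F'^\times\otimes\mathbf Q$, because it is algebraic. That subspace meets the free abelian group $F'^\times/k^\times$ in a stable lattice. If it occurs on the right, it is a root of the characteristic polynomial of the endomorphism of $J$ induced by $\varphi'$. In either case $\lambda$ is an algebraic integer.

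**Changing the prime.** As $\lambda$ is not a unit, it has positive valuation at a place above some prime $r\ne p$. Both $F'^\times\otimes\mathbf Q_r$ and $H^1(J,\mathbf Q_r(1))$ embed in $H^1(F',\mathbf Q_r(1))$. So the latter has a finite-dimensional stable subspace on which $\varphi'^*$ has an eigenvalue of positive valuation.

Hence there is a nonzero character $c:\mathrm{Gal}(F'^{\rm sep}/F')\to\mathbf Z_r$ with $\varphi'^{\,n*}c\to0$. Every finite layer of the $\mathbf Z_r$-extension defined by $c$ is split by some $\varphi'^{\,n}$. By (5.1), this extension lies in the compositum of $F'$ with the Galois closure of the tower of $\varphi$. The Galois group of that compositum over $F'$ is an open subgroup of $G(\varphi)$. ∎

## 6. Standard Λ-varieties

In §§6 and 7, and in §8.1, we extend $K$ whenever convenient.

Let $Z$ be a $T$-torsor over $A$. A dominant endomorphism of $Z$ induces on $A$ an isogeny followed by a translation. On the fibres it is equivariant for a fixed isogeny of $T$. So it is finite étale.

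Spread out $Z$ and a rational point $z_0$ to a pointed torsor $\mathcal Z$ over an abelian scheme. Every dominant endomorphism fixing $z_0$ extends to a finite flat endomorphism of $\mathcal Z$, since isogenies and isomorphisms of rigidified line bundles extend.

Now let $X\dashrightarrow Z$ be a dominant rational map from a Λ-variety, and suppose that almost all $\psi_\mathfrak l$ descend to endomorphisms of $Z$. Taking for $z_0$ the image of a special point, we see that $Z$ is standard.

On a standard $Z$, reduction modulo $\mathfrak l$ gives $\psi_\mathfrak l(tz)=t^{N\mathfrak l}\psi_\mathfrak l(z)$. On the Tate modules of $A$, Frobenius elements act through the commuting maps $\psi_\mathfrak l$. The Galois action is therefore abelian, and $A$ has complex multiplication by Faltings' isogeny and semisimplicity theorems [Fa].

**Lemma 6.1.** *Let $Z$ be standard.*

1. *Let $I\subsetneq Z$ be closed. Suppose that for infinitely many $\mathfrak l$, the inclusion $\psi_\mathfrak l^{-1}(I)\subset I$ holds on the generic fibre of some open neighbourhood of $\mathcal Z_\mathfrak l$. Then $I=\emptyset$.*
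2. *Let $\mathbb V$ be a local system on a dense Zariski open subset of $Z$. If $\psi_\mathfrak l^*\mathbb V\cong\mathbb V$ generically for almost all $\mathfrak l$, then $\mathbb V$ extends to $Z$.*
3. *Every geometrically connected finite étale $Z'\to Z$ is a cover by a standard Λ-variety.*
4. *Every dominant Λ-map $X\dashrightarrow Z$, with $X$ geometrically integral, factors through a Λ-map to such a $Z'$ with geometrically integral generic fibre.*

*Proof.* (1) Let $\mathcal I\subset\mathcal Z$ be the reduced closure of $I$. The scheme $\psi_\mathfrak l^{-1}(\mathcal I)$ is flat over the base, with reduced generic fibre. So near $\mathcal Z_\mathfrak l$ it is a closed subscheme of $\mathcal I$. The ideal of $\mathcal I_\mathfrak l$ is therefore contained in its own Frobenius power. By Nakayama's lemma, $\mathcal I_\mathfrak l$ is empty or all of $\mathcal Z_\mathfrak l$. For large $\mathfrak l$ this forces $I=\emptyset$.

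(2) Apply (1) to the union of the divisors around which the monodromy is nontrivial.

(3) The action of $T$ lifts to $Z'$ after an isogeny. The kernel of this isogeny acts by deck transformations, so a quotient torus $T'$ acts freely. Then $Z'/T'\to A$ is finite étale, so $Z'$ is a torus torsor over an abelian variety.

Choose a rational point of $Z'$ above $z_0$. Modulo a large prime $\mathfrak l$, Frobenius lifts to this pointed cover. By specialization of the fundamental group, so does $\psi_\mathfrak l$. Uniqueness of pointed lifts shows that the lifts commute and reduce to Frobenius.

(4) Let $Z'$ be the normalization of $Z$ in the algebraic closure of $K(Z)$ in $K(X)$. It is a Λ-variety. By Lemma 2.2(2) and part (1), its branch locus over $Z$ is empty. ∎

## 7. Birational uniformization

Throughout this section $X$ is a normal, geometrically integral Λ-variety. We write $\mathrm{Alb}(X)$ for the Albanese variety of a smooth projective model.

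**Lemma 7.1.** *The Albanese map is a dominant Λ-map to a standard Λ-variety.*

*Proof.* Base the map at a smooth rational special point. Almost every $\psi_\mathfrak l$ induces an endomorphism of $\mathrm{Alb}(X)$. For almost all $\mathfrak l$ it reduces to Frobenius, since the image of $\mathcal X_\mathfrak l$ generates the reduction. So $\psi_\mathfrak l^m-1$ is an isogeny for $m\ge1$, and Teichmüller points map to torsion points.

By Raynaud's theorem [Ra], an irreducible subvariety with dense torsion points is a translate of an abelian subvariety. Hence the map is dominant. ∎

**Proposition 7.2.** *Let $f:X\dashrightarrow Z$ be a dominant Λ-map to a standard Λ-variety with abelian base $A$. Suppose that $\dim Z<\dim X$, and that no cover of $X$ has Albanese variety of dimension greater than $\dim A$.*

*After replacing $X$ by a cover and $Z$ by a finite étale cover, $f$ has geometrically integral generic fibre, and there is $t\in K(X)\setminus K(Z)$ such that*
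$$\psi_\mathfrak l^*t=c_\mathfrak l\,t^{N\mathfrak l},\qquad c_\mathfrak l\in K(Z)^\times,\quad\text{for almost all }\mathfrak l. \tag{7.1}$$

*Proof.* By Lemma 6.1(4), we may assume that the generic fibre is geometrically integral. Put $F=\overline K(X)$ and $C=\overline K(Z)$.

**Step 1: classes on the generic fibre.** Choose a large prime $\mathfrak q$ of degree one, and put $U=U(\psi_\mathfrak q)$. Shrink $U$ so that $f|_U$ is a smooth morphism and, over $\mathbf C$, a topological fibre bundle onto its image with connected fibres [Ve, Cor. 5.1].

Choose an ordinary point $x\in U$ at $\mathfrak q$. It is a Hecke point by Proposition 4.1. Let $\varphi$ be a power of $\psi_\mathfrak q$ fixing $x$. By (O2), no eigenvalue of $d\varphi_x$ is zero or a unit. Extend $K$ so that $x$ is rational.

The closure of the fibre of $f|_U$ through $x$ is stable under $\varphi$ and under almost all $\psi_\mathfrak l$. Proposition 5.1 applies to its normalization $X_0$. Since $j_n$ is a local isomorphism at $x$, the tower of $\varphi|_{X_0}$ is generically a component of the restriction of the tower of $\varphi$. So $G(\varphi|_{X_0})$ is a quotient of the monodromy group of the tower on this fibre.

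By local triviality, that monodromy group is the same on every fibre. It is therefore $\mathrm{Gal}(F_\infty\overline C/F\overline C)$, and this group has an open subgroup surjecting onto some $\mathbf Z_r$.

Replace $X$ by the Galois closure of a high level $Y_n$, and $Z$ by the cover from Lemma 6.1(4). Update $F$, $C$ and $U$ accordingly, but keep $F_\infty$. Then
$$H=\mathrm{Hom}_{\rm cont}\bigl(\mathrm{Gal}(F_\infty\overline C/F\overline C),\mathbf Q_r(1)\bigr)\subset H^1(F\overline C,\mathbf Q_r(1))$$
is nonzero. It lies in the finite-dimensional space $H^1(U_{\overline C},\mathbf Q_r(1))$. It is stable under $\mathrm{Gal}(\overline C/C)$. By the last sentence of §3, it is also stable under any extension of $\psi_\mathfrak l^*$, for almost all $\mathfrak l$.

**Step 2: the generic fibre has trivial Albanese variety.** Take a smooth projective model of $f$ over an open subset of $Z$. Let $\mathbb V$ be the local system of the groups $H^1(-,\mathbf Q)$ of its fibres. The map $\psi_\mathfrak l$ induces dominant rational maps between general fibres. So it induces generically an injection $\psi_\mathfrak l^*\mathbb V\to\mathbb V$, which is an isomorphism by rank. By Lemma 6.1(2), $\mathbb V$ extends to $Z$.

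The group $\pi_1(Z(\mathbf C))$ is nilpotent. The connected algebraic monodromy group of $\mathbb V$ is semisimple [De, 4.2.9]. Hence the monodromy is finite. By Lemma 6.1(3), we can make it trivial by pulling back to an étale cover of $Z$ and normalizing $X$ in the resulting function field.

By the global invariant cycle theorem [De, 4.1.1], $H^1$ of a smooth projective model of $X$ now surjects onto each fibre of $\mathbb V$. If $\mathbb V\ne0$, the Albanese map of $X$ is nonconstant on general fibres of $f$. But by hypothesis $\mathrm{Alb}(X)\to A$ is an isogeny, and these fibres map to points of $A$. So $\mathbb V=0$. This is a statement about the geometric generic fibre, so we may return to the situation at the end of Step 1.

**Step 3: the function $t$.** By Step 2, $\mathrm{Pic}(U_{\overline C})$ is finitely generated. Kummer theory then gives $H\subset\mathcal L\otimes\mathbf Q_r$, where $\mathcal L=(F\overline C)^\times/\overline C^\times$ is a free abelian group.

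Let $M\subset\mathcal L$ be the smallest saturated subgroup with $H\subset M\otimes\mathbf Q_r$. It has finite positive rank. By minimality, it is stable under $\mathrm{Gal}(\overline C/C)$ and under the $\psi_\mathfrak l^*$, which act injectively.

So $M\otimes\mathbf Q$ is a generically defined local system on $Z$, with finite monodromy, isomorphic to its pullbacks under the $\psi_\mathfrak l$. By Lemma 6.1(2) and (3), it becomes trivial on a standard étale cover of $Z$. Pull back to that cover.

By Hilbert's Theorem 90, a basis of $M$ lifts to functions $t_1,\dots,t_e\in K(X)$. Then
$$\psi_\mathfrak l^*t_i=c_{i}\prod_jt_j^{b_{ij}},\qquad c_i\in K(Z)^\times,\ b_{ij}\in\mathbf Z .$$
The divisors of the $t_j$ on the projective generic fibre are linearly independent. They remain so modulo almost every $\mathfrak l$. Since $\psi_\mathfrak l^*t_i\equiv t_i^{N\mathfrak l}$, the matrix $(b_{ij})$ is $N\mathfrak l$ times the identity. Take $t=t_1$. ∎

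**Proposition 7.3.** *Suppose that $f:X\dashrightarrow Z$ and $t$ satisfy the conclusion of Proposition 7.2. Then $f$ lifts to a dominant Λ-map from $X$ to a standard Λ-variety that is a $\mathbf G_m$-torsor over $Z$.*

*Proof.* Regard divisors on $Z_{\overline K}$ as functions on the set of prime divisors. Pullback under an étale map is then composition. Put $D_\mathfrak l=\operatorname{div}c_\mathfrak l$. We shall find one divisor $D$ such that
$$D_\mathfrak l=\psi_\mathfrak l^*D-N\mathfrak l\cdot D\quad\text{for almost all }\mathfrak l. \tag{7.2}$$

Fix a large prime $\mathfrak q$ of residue characteristic $r$, and put $\varphi=\psi_\mathfrak q$ and $q=N\mathfrak q$. Commutativity and (7.1) give
$$(\psi_\mathfrak l^*-N\mathfrak l)D_\mathfrak q=(\varphi^*-q)D_\mathfrak l. \tag{7.3}$$

A *chain over $E_0$* is a sequence of prime divisors $\mathbf E=(E_0,E_1,\dots)$ with $\varphi(E_{i+1})=E_i$. The map $\varphi$ acts bijectively on chains. Put
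$$s(\mathbf E)=\sum_{i\ge0}q^iD_\mathfrak q(E_{i+1})\in\mathbf Z_r .$$
Then $s(\varphi\mathbf E)=q\,s(\mathbf E)+D_\mathfrak q(E_0)$. We claim that also
$$s(\psi_\mathfrak l\mathbf E)=N\mathfrak l\cdot s(\mathbf E)+D_\mathfrak l(E_0). \tag{7.4}$$
Indeed, by (7.3) the difference $u$ of the two sides satisfies $u(\varphi\mathbf E)=q\,u(\mathbf E)$. So $u$ is divisible by every power of $q$, and vanishes.

Next we show that $s$ vanishes on all chains over $E_0$, for all but finitely many $E_0$. Shrink $U=U(\varphi)\subset X$ so that $f|_U$ is a smooth morphism and $t$ is a unit on $U$. Suppose $E_0$ meets $f(U)$. A divisor of $U$ above $E_0$ defines a valuation of $\varphi^{n*}F$. It agrees with $\operatorname{ord}_{E_n}$ on $\varphi^{n*}C$. Here $F=\overline K(X)$ and $C=\overline K(Z)$.

The fields $\varphi^{n*}F$ and $C$ are linearly disjoint over $\varphi^{n*}C$. So the two valuations have a common extension to $F$. This extension takes integer values, because $\pi_n$ is étale over $U$. Apply it to the identity
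$$\varphi^{n*}t=t^{q^n}\prod_{i=0}^{n-1}\bigl(\varphi^{(n-1-i)*}c_\mathfrak q\bigr)^{q^i}.$$
The result is $s(\mathbf E)\equiv0\pmod{q^n}$ for every $n$. Hence $s(\mathbf E)=0$.

Let $I$ be the union of the finitely many $E_0$ over which $s$ depends on the choice of chain. For almost all $\mathfrak l$, Lemma 2.2 shows that the commuting square formed by $\varphi$ and $\psi_\mathfrak l$ on $Z$ is cartesian. So every chain over $\psi_\mathfrak l(E_0)$ is the image of a chain over $E_0$. By (7.4), $\psi_\mathfrak l^{-1}(I)\subset I$. Lemma 6.1(1) gives $I=\emptyset$.

Thus $s$ defines a divisor with coefficients in $\mathbf Z_r$ satisfying (7.2). Applying a $\mathbf Q$-linear projection $\mathbf Q_r\to\mathbf Q$ gives a rational solution. Replacing $t$ by a power gives an integral solution $D$.

Let $Z_1\to Z$ be the $\mathbf G_m$-torsor with local fibre coordinates $t/g$, where $g$ is a local equation of $D$. By (7.2), almost all $\psi_\mathfrak l$ induce regular endomorphisms of $Z_1$. The map $\mathrm{Pic}(A)\to\mathrm{Pic}(Z)$ is surjective, so $Z_1$ is a torus torsor over $A$. The map $(f,t):X\dashrightarrow Z_1$ is dominant, so $Z_1$ is standard. ∎

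**Theorem 7.4.** *Some Galois cover of $X$ is Λ-birational to a standard Λ-variety.*

*Proof.* By Lemma 7.1, the Albanese dimension of a cover is at most $\dim X$. Choose a cover for which it is maximal, and start with its Albanese map. Apply Propositions 7.2 and 7.3 repeatedly. The dimension of the abelian base never changes, so we reach a generically finite Λ-map from a cover to a standard Λ-variety. Pass to the Galois closure over $X$, and apply Lemma 6.1(4). ∎

## 8. Proofs of the main theorems

### 8.1. Theorem A

We use the following fact.

$(\ast)$ Let $g:Y'\to Y$ be a dominant morphism of normal varieties, quasi-finite at $y$. If $h$ is a rational map on $Y$ and $hg$ is defined at $y$, then $h$ is defined at $g(y)$.

Indeed, going-down gives $\mathcal O_{Y',y}\cap K(Y)=\mathcal O_{Y,g(y)}$.

Let $X'\to X$ be the cover of Theorem 7.4, with group $\Gamma$ and birational Λ-map $j:Z\dashrightarrow X'$. For $\gamma\in\Gamma$, the maps $\gamma^{-1}\psi_\mathfrak l\gamma$ and $\psi_\mathfrak l$ differ by an element of $\Gamma$. They agree modulo $\mathfrak l$, so they are equal for almost all $\mathfrak l$.

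**The map $j$ is an open immersion.** If $j$ is defined at $z$, then so is $j\psi_\mathfrak l=\psi_\mathfrak lj$. By $(\ast)$, $j$ is defined at $\psi_\mathfrak l(z)$. Lemma 6.1(1) shows that the indeterminacy locus is empty. The same argument shows that each $j^{-1}\gamma j$ is a morphism $Z\to Z$.

The map $\psi_\mathfrak l$ is quasi-finite on a neighbourhood of $\mathcal X'_\mathfrak l$. On the preimage of that neighbourhood, if $j$ is quasi-finite at $z$, then it is quasi-finite at $\psi_\mathfrak l(z)$. By Lemma 6.1(1) again, $j$ is quasi-finite everywhere. By Zariski's main theorem it is an open immersion.

Since $\psi_\mathfrak l:Z\to Z$ is finite, $Z$ is closed in $\psi_\mathfrak l^{-1}(Z)$. It is also dense there, so $\psi_\mathfrak l^{-1}(Z)=Z$. This proves (1). The last assertion of the theorem follows by induction on dimension, applied to $X'\setminus Z$.

**Invariant vector fields extend.** Let $\delta\ne0$ be a vector field on $Z$ coming from $\mathrm{Lie}\,T$. Let $E$ be a prime divisor in $X'\setminus Z$. Take $\mathfrak l$ large, and put $q=N\mathfrak l$.

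Near a generic point of the reduction of $E$, the pullback $\psi_\mathfrak l^*E$ is supported on $E$. Reduction modulo $\mathfrak l$ shows that it equals $qE$ there. Let $m$ be the order of $\delta$ along $E$ as a section of the logarithmic tangent sheaf. In characteristic zero, $\psi_\mathfrak l$ is log étale at the generic point of $E$. As $d\psi_\mathfrak l(\delta)=q\,\psi_\mathfrak l^*\delta$, we get $m=qm$, so $m=0$. By normality, $\delta$ is a regular derivation of $\mathcal O_{X'}$.

**The action extends.** Consider the rational Λ-map $a:T\times X'\dashrightarrow X'$. For $h\in\mathcal O_{X',x}$, the expansion of $a^*h$ along $\{1\}\times X'$ is $\exp(\sum_i\log(t_i)\delta_i)h$, whose coefficients lie in $\mathcal O_{X',x}$. By faithful flatness of completion, $a$ is defined along $\{1\}\times X'$.

By $(\ast)$, its indeterminacy locus $I$ satisfies $\psi_\mathfrak l^{-1}(I)\subset I$ near the fibre at $\mathfrak l$. Cover $X'$ by the images of standard Λ-varieties $Z_i$. The preimage of $I$ in $T\times Z_i$ misses $\{1\}\times Z_i$, so it is empty by Lemma 6.1(1). Thus $I=\emptyset$, which proves (2). ∎

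### 8.2. Theorem B

We return to the original field $K$. Let $X$ be a normal integral Λ-variety over $K$. Let $Z\to X_L$ uniformize a geometric component, for a finite extension $L/K$. By Proposition 4.1, we can choose an ordinary Hecke point $x$ of $X$ that is the image of a point $z$ at which this map is étale. The point $z$ is special.

Let $\mathfrak a$ fix $x$ and be prime to a suitable finite set, with $\mathfrak a\ne(1)$. Some power $\psi_\mathfrak a^h$ is a product of Frobenius lifts over $L$ and fixes $z$. Its differential preserves the exact sequence
$$0\to\mathrm{Lie}\,T\to T_zZ\to\mathrm{Lie}\,A\to0.$$
On the left it is the scalar $N\mathfrak a^h$. On the right it is a product of commuting lifts of Frobenius endomorphisms. So there it is semisimple, with eigenvalues of absolute value $N\mathfrak a^{h/2}$ by Weil's theorem. In particular,
$$(d\psi_\mathfrak a)_x\ \text{ is invertible and semisimple.} \tag{8.1}$$

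If $K$ has no CM subfield, every type is constant in $\tau$ [Se, Ch. II §3]. Since $n_{\rm id}=1$, we get $|\chi_i(\mathfrak a)|=N\mathfrak a$ for all $i$. Hence $A=0$. So $X'$ is a normal variety on which $T$ acts with an open orbit isomorphic to $T$, that is, a toric variety. ∎

### 8.3. Theorem C

**Relations among the Frobenius lifts.** We claim that there is a modulus $\mathfrak m$ with the following property. Every $\alpha\in R(\mathbf Q)\subset K^\times$ with $\alpha\equiv1\pmod{\mathfrak m}$ satisfies
$$(\alpha)=\mathfrak a\mathfrak b^{-1},\qquad \psi_\mathfrak a=\psi_\mathfrak b\ \text{ on }X, \tag{8.2}$$
for some integral ideals $\mathfrak a,\mathfrak b$ supported on the primes occurring in $(\alpha)$.

The relation survives multiplying $\mathfrak a$ and $\mathfrak b$ by a common ideal. So we may treat each normalized component separately. Take $x$ as in §8.2. Choose $\mathfrak m$ divisible by the real places, by the excluded primes, and by the conductors of $K(x)$ and of the $\chi_i$.

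Then $\sigma_{(\alpha)}$ fixes $x$, so we can choose $\mathfrak a$ and $\mathfrak b$ both fixing $x$. By the definition of $R$, we have $\chi_i(\mathfrak a)=\chi_i(\mathfrak b)$ for all $i$. By (8.1), the differentials of $\psi_\mathfrak a$ and $\psi_\mathfrak b$ at $x$ are equal. By (O1), the maps are equal. This proves (8.2).

**Proof of (1).** Choose a surjection $Q\to R$ with connected kernel, where $Q$ is a product of Weil restrictions of $\mathbf G_m$. By Lang's theorem and Hensel's lemma, $Q(\mathbf A_f)\to R(\mathbf A_f)$ is open. Let $R_0\subset R(\widehat{\mathbf Z})$ be the image of a compact open subgroup, small enough that its elements are congruent to $1$ modulo the finite part of $\mathfrak m$. It has finite index in $R(\widehat{\mathbf Z})$.

Let $y$ be a special point and $u\in R_0$. Choose a finite set $S'$ of rational primes containing those below $\mathfrak m$, those below the ramified primes of $K(y)/K$, and those below the exceptions to (2.1) for $y$.

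By weak approximation for $Q$, there is $\alpha\in R(\mathbf Q)$ close to $u$ at $S'$ and close to $1$ at infinity. By (8.2) and (2.1), $\sigma_{(\alpha)}$ fixes $y$. By Artin reciprocity, $u$ acts on $K(y)$ as $\sigma_{(\alpha)}^{-1}$. So $R_0$ fixes every special point, and $K_X$ lies in a finite extension of $K^{\rm cm}$.

If $K$ has no CM subfield, then $R$ is the norm-one torus. In that case $K^{\rm cm}$ is the compositum of $\mathbf Q^{\rm ab}$ with the narrow Hilbert class field.

**Proof of (2).** The group $\mathcal O_K^\times$ is infinite, and $R(\mathbf Q)$ contains a subgroup of finite index in it. So $\dim R>0$. For almost every prime $p$ split completely in $K$, the group $R_0$ contains $R(\mathbf Z_p)\cong(\mathbf Z_p^\times)^{\dim R}$. Hence $R_0$ contains infinitely many elements of order two lying in $\prod_{\mathfrak p\in P}\mathcal O_\mathfrak p^\times$.

Let $K_P$ be the union of the ray class fields with conductor supported on $P$. The kernel of $\prod_{\mathfrak p\in P}\mathcal O_\mathfrak p^\times\to\mathrm{Gal}(K_P/K)$ is the closure of $\mathcal O_K^\times$. This kernel is topologically finitely generated, so it has only finitely many elements of order two. Thus $R_0$ does not fix $K_P$, and $K_P\not\subset K_X$. ∎
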